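# Explicit matrices of sign-rank $N^{9/16-o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit an explicit $N\times N$ sign matrix whose sign-rank is at least of order $N^{9/16}/\log^{7/4}N$. The classical bound for explicit matrices is Forster's $\sqrt N$, which is the most that his spectral inequality can give. Our proof rests on a new inequality, valid for every sign matrix, that bounds the sign-rank in terms of the operator norm and the Schatten 4-norms of small submatrices. We estimate both quantities for a matrix defined by the norm form of $\mathbb F_{p^2}$, using Lewko's recent Szemerédi–Trotter theorem over prime fields. This gives an explicit function of two $\ell$-bit inputs with unbounded-error communication complexity at least $9\ell/16-O(\log \ell)$.

*Keywords:* sign-rank, explicit constructions, unbounded-error communication, matrix scaling, Schatten norms, incidence geometry.

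## 1. Introduction

The sign-rank of a matrix with entries $\pm1$ is the smallest rank of a real matrix with the same pattern of signs. This quantity appears under several names. In learning theory it is the least dimension in which a concept class can be realized by half-spaces [Ben-David, Eiron and Simon (2002)]. Its logarithm is the communication complexity in the unbounded-error model [Paturi and Simon (1986)]. It also yields size lower bounds for threshold circuits of depth two [Forster et al. (2001)]. By a counting argument of Alon, Frankl and Rödl (1985), almost every $N\times N$ sign matrix has sign-rank of order $N$.

Can one write down such a matrix? The counting argument produces no example, and for many years no superlogarithmic bound was known for any explicit family. The task has two parts: (i) to find a property that forces the sign-rank to be large, and (ii) to verify this property for a specific matrix.

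Forster (2002) proved that a small operator norm is such a property, and deduced that Hadamard matrices have sign-rank at least $\sqrt N$. His inequality was refined and applied in many directions; see Forster et al. (2001), Linial et al. (2007), Razborov and Sherstov (2010) and Alon, Moran and Yehudayoff (2016). Hatami et al. (2022) give an account of the available methods and their limits. Since every sign matrix has operator norm at least $\sqrt N$, Forster's inequality cannot go beyond $\sqrt N$. We know of no published explicit square matrix with a polynomially larger bound.

We raise the exponent from $1/2$ to $9/16$. For part (i), we show that a matrix of low sign-rank and small operator norm must contain small weighted submatrices with a large Schatten 4-norm. The argument is elementary. It rescales a low-rank representation of the matrix and then estimates, from above and from below, how much the supports of its rows and of its columns overlap. This is the main contribution of the paper.

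For part (ii), we take a matrix from the theory of randomness extraction. It is a form of the paraboloid variant of Bourgain's (2005) two-source extractor, which was studied by Lewko (2019). Its small submatrices are controlled by the number of right angles spanned by a subset of the plane $\mathbb F_p^2$. The recent incidence theorem of Lewko (2026) allows these to be counted by the method of Pach and Sharir (1992). That theorem and the Deligne–Katz theory of Kloosterman sheaves are the only deep results we use. A linear lower bound for an explicit matrix remains open.

Section 2 defines the matrix. Section 3 recalls the spectral bound and introduces the local quantity that supplements it. The general inequality is proved in Section 4, and the two norms of our matrix are estimated in Section 5. Section 6 combines these into the main result, Theorem 6.1. The arithmetic lemmas are collected in the Appendix.

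**Notation.** For a vector or a matrix $A$, $|A|_q$ is the $\ell_q$ norm of its entries. The operator norm is $\|A\|$, and the Schatten 4-norm is given by $\|A\|_4^4=\operatorname{tr}[(AA^*)^2]$. We write $A_{i\cdot}$ and $A_{\cdot j}$ for rows and columns, $A\circ B$ for the entrywise product and $\langle A,B\rangle=\sum_{i,j}A_{ij}B_{ij}$. The relation $A\preceq B$ means that $B-A$ is positive semidefinite. For a vector $\alpha$, $D_\alpha$ is the diagonal matrix with diagonal $\alpha$. We put $e_p(t)=\exp(2\pi\mathrm i t/p)$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

## 2. Statement of the problem

A real matrix $X$ *represents* $M\in\{-1,1\}^{n\times n}$ if $M_{ij}X_{ij}>0$ for all $i,j$. The sign-rank $\operatorname{rank}_\pm(M)$ is the least rank of a matrix that represents $M$. We look for matrices of large sign-rank that can be computed deterministically in time polynomial in their size.

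Let $p$ be an odd prime and $\mathbb F=\mathbb F_{p^2}$. The trace and the norm from $\mathbb F$ to $\mathbb F_p$ are
$$\operatorname{Tr}z=z+z^p,\qquad \operatorname{Nm}z=z^{p+1}.$$
Define $h:\mathbb F_p\to\{-1,1\}$ by $h(t)=1$ if $t\in\{0,1,\dots,(p-1)/2\}$ and $h(t)=-1$ otherwise. Our matrix is
$$
M_p=\Big(h\big(\operatorname{Nm}(1+xy)\big)\Big)_{x,y\in\mathbb F^*}. \tag{2.1}
$$
It has $N=p^2-1$ rows and columns. Given a description of $\mathbb F$, each entry is computable in time polynomial in $\log N$.

## 3. Link with the spectral bound

For an $n\times n$ sign matrix $M$ of sign-rank $d$, it is convenient to work with the ratio
$$k=n/d,$$
which we want to bound from above. In this notation, Forster's inequality reads $k\le\|M\|$.

To see what a better bound has to exclude, suppose that $M_{ij}$ is the sign of $\langle a_i,b_j\rangle$ for unit vectors in $\mathbb R^d$. Suppose also that, up to sign, the $a_i$ and the $b_j$ form $d$ tight clusters of size $k$ around the coordinate axes. Each cluster then produces a $k\times k$ submatrix of $M$ of rank one. When $k<\sqrt n$, such submatrices are too small to affect the operator norm. We therefore need a quantity that is sensitive to small submatrices.

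For an integer $m\ge1$, let
$$\mathcal B(m)=\{\alpha\in[0,\infty)^n:\ |\alpha|_2\le1,\ |\alpha|_1\le\sqrt m\}.$$
This set contains every nonnegative unit vector with at most $m$ nonzero entries. For a complex $n\times n$ matrix $M$, define
$$
\rho_m(M)=\max_{\alpha,\beta\in\mathcal B(m)}\big\|D_\alpha^{1/2}MD_\beta^{1/2}\big\|_4^4
=\max_{\alpha,\beta\in\mathcal B(m)}\sum_{i,i'}\alpha_i\alpha_{i'}\Big|\sum_j\beta_jM_{ij}\overline{M_{i'j}}\Big|^2. \tag{3.1}
$$
The map $M\mapsto\rho_m(M)^{1/4}$ is a norm. It is invariant under transposition and does not increase on passing to a submatrix.

Every sign matrix satisfies $\rho_m(M)\ge\min(m,n)$, as one sees by taking $\alpha$ to be a coordinate vector. If $M$ has an $a\times a$ submatrix of rank one with $a\le m$, then $\rho_m(M)\ge a^2$. For the Sylvester–Hadamard matrix of order $n=4^r$, this gives $\rho_{\sqrt n}\ge n$. The next section shows that a polynomial saving over this value leads to a polynomial improvement on $\sqrt n$, provided that the operator norm stays close to $\sqrt n$.

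## 4. A local bound on the sign-rank

Throughout this section, $M$ is an $n\times n$ sign matrix of sign-rank $d$, $k=n/d$, and $m$ is an integer such that
$$m\ge\|M\|^2/k. \tag{4.1}$$

### 4.1. A balanced representation

Multiplying rows and columns by positive numbers preserves both the rank and the signs of a representation. Sinkhorn (1964) used such scalings to equalize row and column sums. Barthe (1998) and Forster (2002) used them, in effect, to equalize the diagonal of a projector. We need both kinds of control at once, and we obtain them by adding the corresponding potentials.

**Proposition 4.1.** *There is a matrix $X$ of rank $d$ that represents $M$ and has the following properties. If $P$ and $Q$ are the orthogonal projectors onto the column spaces of $X$ and $X^\top$, then for all $i$ and $j$,*
$$
|X_{i\cdot}|_2^2+kP_{ii}+\frac{|X_{i\cdot}|_1}{\sqrt m}=3,\qquad
|X_{\cdot j}|_2^2+kQ_{jj}+\frac{|X_{\cdot j}|_1}{\sqrt m}=3. \tag{4.2}
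$$
*Moreover, $n\le|X|_2^2\le3n$ and $|X|_1\le3n\sqrt m$.*

*Proof.* Let $R=UV^\top$ represent $M$, with $U,V\in\mathbb R^{n\times d}$. Representing $M$ is an open condition, so we may assume that all $d\times d$ minors of $U$ and $V$ are nonzero. For $s,t\in\mathbb R^n$, let $X(s,t)$ have entries $e^{s_i+t_j}R_{ij}$, and put
$$
L_U(s)=\frac k2\log\det\big(U^\top\operatorname{diag}(e^{2s_i})\,U\big).
$$
Define $L_V(t)$ in the same way, and consider
$$
F(s,t)=\frac12|X(s,t)|_2^2+\frac{|X(s,t)|_1}{\sqrt m}+L_U(s)+L_V(t)-3\sum_is_i-3\sum_jt_j .
$$
This function is smooth. Since $kd=n$, it is unchanged when the same constant is added to every $s_i$ and subtracted from every $t_j$.

Expand the determinant by the Cauchy–Binet formula and keep only the term indexed by the $d$ largest coordinates of $s$. These coordinates sum to at least $(d/n)\sum_is_i$. Hence $L_U(s)\ge\sum_is_i-\kappa$, and likewise $L_V(t)\ge\sum_jt_j-\kappa$, where $\kappa$ does not depend on $s$ or $t$. It follows that
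$$
F(s,t)\ge\sum_{i,j}\Big[\frac12R_{ij}^2e^{2(s_i+t_j)}-\frac2n(s_i+t_j)\Big]-2\kappa .
$$
Each bracket is bounded below and tends to $+\infty$ as $|s_i+t_j|\to\infty$. Thus $F$ is coercive on the hyperplane $s_1=0$, and by the invariance it attains a global minimum.

Let $X$ be the value of $X(s,t)$ at a minimizer. It has rank $d$ and represents $M$. Its column space is that of $\operatorname{diag}(e^{s_i})U$, so $\partial L_U/\partial s_i=kP_{ii}$. Similarly, $\partial L_V/\partial t_j=kQ_{jj}$. The equation $\nabla F=0$ is therefore (4.2).

Summing (4.2) over $i$ and using $\operatorname{tr}P=d$, we get
$$|X|_2^2+|X|_1/\sqrt m=2n,$$
which gives both upper bounds. Since $X$ represents $M$ and has rank $d$, (4.1) yields
$$|X|_1=\langle M,X\rangle\le\|M\|\sqrt d\,|X|_2\le\sqrt{mn}\,|X|_2 .$$
So $|X|_2^2+\sqrt n\,|X|_2\ge2n$, that is, $|X|_2\ge\sqrt n$. $\square$

### 4.2. Bounds on the overlaps

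Fix $X$ as in Proposition 4.1. Define the overlaps of its rows and of its columns by
$$
\Omega_{ii'}=\sum_j|X_{ij}||X_{i'j}|,\qquad \Omega'_{jj'}=\sum_i|X_{ij}||X_{ij'}| .
$$
Let $T_i$ index the $\min(m,n)$ largest entries of the $i$th row of $\Omega$, and put
$$w_i=\sum_{i'\in T_i}\Omega_{ii'}^4,\qquad W=\sum_iw_i .$$
Define $T'_j$, $w'_j$ and $W'$ from $\Omega'$ in the same way. Finally, define $\tau>0$ by
$$\max(W,W')=\tau^2\,\frac{nk^2}{m}. \tag{4.3}$$
The setting is symmetric under transposition, so each statement about rows has a counterpart for columns.

We bound $\tau$ from below and from above. Both bounds use the following lemma, which converts domination in the semidefinite order into an entrywise estimate.

**Lemma 4.1.** *Let $G$ be a symmetric matrix with $0\preceq G\preceq XX^\top$ and $G^2\preceq kXX^\top$. Then*
$$
|G|_4^4\le\sum_{i,i'}G_{ii'}^2\Omega_{ii'}^2\le(\tau^2+6\tau)\frac{nk^2}{m}.
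$$

*Proof.* Write $K=XX^\top$, and let $\Psi$ be the middle sum. By the Schur product theorem, the matrix $G\circ G\circ(K-G)\circ(K+G)$ is positive semidefinite, so the sum of its entries is nonnegative. Since $|K_{ii'}|\le\Omega_{ii'}$, this gives
$$|G|_4^4\le\sum_{i,i'}G_{ii'}^2K_{ii'}^2\le\Psi .$$

Now split $\Psi$ according to whether $i'\in T_i$. By the Cauchy–Schwarz inequality, the terms with $i'\in T_i$ contribute at most
$$|G|_4^2\sqrt W\le\sqrt{\Psi W}\le(\Psi+W)/2 .$$
If $i'\notin T_i$, then $\Omega_{ii'}^4\le w_i/m$. Moreover, $\sum_{i'}G_{ii'}^2=(G^2)_{ii}\le kK_{ii}\le3k$ by (4.2). The remaining terms therefore contribute at most
$$3k\sum_i\sqrt{w_i/m}\le3k\sqrt{nW/m}.$$
Hence $\Psi\le W+6k\sqrt{nW/m}$, and (4.3) completes the proof. $\square$

The lower bound says that the rows and the columns of an approximately sparse matrix of low rank cannot both have small overlaps.

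**Proposition 4.2.** *We have $\tau^2+6\tau\ge1/1728$.*

*Proof.* Put $\lambda=\sqrt{k/2}$. Let $Y=U_+\Sigma_+V_+^\top$ be the part of the singular value decomposition of $X$ that corresponds to singular values at least $\lambda$. At most $d$ nonzero singular values are discarded, so
$$\langle Y,X\rangle=|Y|_2^2\ge|X|_2^2-d\lambda^2\ge n/2 .$$
Hölder's inequality gives $\langle Y,X\rangle\le|Y|_4|X|_{4/3}\le|Y|_4|X|_1^{1/2}|X|_2^{1/2}$. By Proposition 4.1,
$$
|Y|_4^4\ge\frac{(n/2)^4}{9n^2m\cdot3n}=\frac{n}{432\,m}. \tag{4.4}
$$

Let $a_i$ and $b_j$ be the rows of $U_+(\lambda\Sigma_+)^{1/2}$ and $V_+(\lambda\Sigma_+)^{1/2}$, so that $\langle a_i,b_j\rangle=\lambda Y_{ij}$. Their Gram matrices are
$$G=\lambda U_+\Sigma_+U_+^\top,\qquad G'=\lambda V_+\Sigma_+V_+^\top .$$
Every retained singular value $\sigma$ satisfies $\lambda\sigma\le\sigma^2$ and $(\lambda\sigma)^2\le k\sigma^2$. Thus Lemma 4.1 applies to $G$, and its transposed form applies to $G'$. Passing to tensor powers, as in Welch (1974), we obtain
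$$
\lambda^4|Y|_4^4=\Big\langle\sum_ia_i^{\otimes4},\sum_jb_j^{\otimes4}\Big\rangle\le|G|_4^2\,|G'|_4^2\le(\tau^2+6\tau)\frac{nk^2}{m}.
$$
Since $\lambda^4=k^2/4$, comparison with (4.4) proves the claim. $\square$

The upper bound is where $\rho_m(M)$ enters. We control the overlaps of the columns by those of the rows, and conversely.

**Proposition 4.3.** *We have $\tau^4k^5\le3^9(\tau^2+6\tau)\,m\,\rho_m(M)^2$.*

*Proof.* Write $\rho=\rho_m(M)$. Let $X=U\Sigma V^\top$ be a singular value decomposition with $\Sigma$ of size $d\times d$. Let $a_i$ and $b_j$ now be the rows of
$$U\Sigma(I+\Sigma^2/k)^{-1/2}\qquad\text{and}\qquad V(I+\Sigma^2/k)^{1/2}.$$
Then $X_{ij}=\langle a_i,b_j\rangle$, and (4.2) gives
$$|b_j|_2^2=Q_{jj}+|X_{\cdot j}|_2^2/k\le3/k .$$
The Gram matrix $G$ of the $a_i$ has the same eigenvectors as $XX^\top$, with eigenvalues $\sigma^2/(1+\sigma^2/k)\le\min(\sigma^2,k)$. It therefore satisfies the hypotheses of Lemma 4.1. In particular, $|G|_2^2\le k|X|_2^2\le3kn$.

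Fix a column index $l$, and put $\alpha_i=|X_{il}|$. By (4.2), $\alpha/3\in\mathcal B(m)$. Since $|X_{ij}|=M_{ij}\langle a_i,b_j\rangle$, we have for every $j$
$$
(\Omega'_{lj})^2=\Big\langle\sum_i\alpha_iM_{ij}a_i,\ b_j\Big\rangle^2\le\frac3k\sum_{i,i'}\alpha_i\alpha_{i'}G_{ii'}M_{ij}M_{i'j}. \tag{4.5}
$$
Let $\beta_j=(\Omega'_{lj})^2/\sqrt{w'_l}$ for $j\in T'_l$, and $\beta_j=0$ otherwise. This is a unit vector with at most $m$ nonzero entries, so $\beta\in\mathcal B(m)$. Multiply (4.5) by $\beta_j$ and sum over $j$. The Cauchy–Schwarz inequality and (3.1) give
$$
\sqrt{w'_l}\le\frac3k\sum_{i,i'}\alpha_i\alpha_{i'}G_{ii'}\sum_j\beta_jM_{ij}M_{i'j}
\le\frac3k\Big(\sum_{i,i'}\alpha_i\alpha_{i'}G_{ii'}^2\Big)^{1/2}(9\rho)^{1/2}.
$$

We square this inequality and sum over $l$. Since $\sum_l|X_{il}||X_{i'l}|=\Omega_{ii'}$, another application of the Cauchy–Schwarz inequality and then Lemma 4.1 yield
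$$
W'\le\frac{81\rho}{k^2}\sum_{i,i'}G_{ii'}^2\Omega_{ii'}
\le\frac{81\rho}{k^2}\,|G|_2\Big(\sum_{i,i'}G_{ii'}^2\Omega_{ii'}^2\Big)^{1/2}
\le81\rho\,n\sqrt{\frac{3(\tau^2+6\tau)}{km}} .
$$
By symmetry, the same bound holds for $W$, and hence for $\tau^2nk^2/m$. Squaring and rearranging gives the result. $\square$

### 4.3. The general inequality

Proposition 4.2 shows that $\tau\ge c$, and Proposition 4.3 can be written as
$$k^5\le3^9\big(\tau^{-2}+6\tau^{-3}\big)\,m\,\rho_m(M)^2 .$$
We have therefore proved the following theorem.

**Theorem 4.1.** *Let $M$ be an $n\times n$ sign matrix, and let $k=n/\operatorname{rank}_\pm(M)$. For every integer $m\ge\|M\|^2/k$,*
$$k^5\le C\,m\,\rho_m(M)^2 .$$

## 5. Norms of the matrix $M_p$

Expand $h$ as $h(t)=\sum_{\xi\in\mathbb F_p}\hat h(\xi)e_p(\xi t)$. We have $\hat h(0)=1/p$. Summing a geometric series gives $|\hat h(\xi)|\le C/\min(\xi,p-\xi)$ for $1\le\xi<p$, so
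$$\sum_\xi|\hat h(\xi)|\le C\log p. \tag{5.1}$$
Let $J$ be the all-ones matrix. Since $\operatorname{Nm}(1+xy)=1+\operatorname{Tr}(xy)+\operatorname{Nm}x\operatorname{Nm}y$, we can write
$$
M_p=\frac1pJ+\sum_{\xi\ne0}\hat h(\xi)e_p(\xi)\,F_\xi,\qquad
(F_\xi)_{xy}=e_p\big(\xi[\operatorname{Tr}(xy)+\operatorname{Nm}x\operatorname{Nm}y]\big). \tag{5.2}
$$
By the triangle inequality, it suffices to estimate the norms of $J/p$ and of each $F_\xi$.

### 5.1. The operator norm

**Proposition 5.1.** *We have $\|M_p\|\le Cp\log p$.*

*Proof.* Clearly $\|J/p\|\le p$. For $\xi\neq0$, the entry $(F_\xi)_{xy}$ depends only on $xy$. After the column permutation $y\mapsto1/y$, the matrix $F_\xi$ becomes a convolution operator on $\mathbb F^*$. Its singular values are therefore
$$\Big|\sum_{z\in\mathbb F^*}\chi(z)\,e_p\big(\xi[\operatorname{Tr}z+\operatorname{Nm}z]\big)\Big|,$$
where $\chi$ ranges over the characters of $\mathbb F^*$. By Lemma A.3, these are at most $2p$. The claim follows from (5.1) and (5.2). $\square$

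### 5.2. The local Schatten norm

Lift $\mathbb F$ to the paraboloid by
$$\varphi(x)=(x,\operatorname{Nm}x)\in\mathbb F\times\mathbb F_p .$$
For a real vector $\alpha$ indexed by $\mathbb F^*$, define its additive energy $E(\alpha)$ by
$$
r_\alpha(z)=\sum_{\varphi(x)-\varphi(x')=z}\alpha_x\alpha_{x'},\qquad E(\alpha)=|r_\alpha|_2^2 . \tag{5.3}
$$
As in the analysis of extractors by Bourgain (2005) and Lewko (2019), the estimate we need reduces to a bound on this energy.

**Proposition 5.2.** *For every integer $m\ge1$,*
$$\rho_m(M_p)\le Cp^{3/2}\Big(\log^3p+\frac mp\Big)\log^4p .$$

*Proof.* Let $\alpha,\beta\in\mathcal B(m)$. Both have $\ell_1$ norm at most $\sqrt N\le p$, so (3.1) gives $\rho_m(J/p)\le1$.

The bilinear form $[(x,s),(y,t)]=\operatorname{Tr}(xy)+st$ is nondegenerate on $\mathbb F\times\mathbb F_p\cong\mathbb F_p^3$. For $\xi\ne0$, the $p^3\times p^3$ matrix with entries $e_p(\xi[z,z'])$ therefore has operator norm $p^{3/2}$. Since $(F_\xi)_{xy}=e_p(\xi[\varphi(x),\varphi(y)])$, expanding the Schatten norm gives
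$$
\begin{aligned}
\big\|D_\alpha^{1/2}F_\xi D_\beta^{1/2}\big\|_4^4
&=\sum_{x,x',y,y'}\alpha_x\alpha_{x'}\beta_y\beta_{y'}\,e_p\big(\xi[\varphi(x)-\varphi(x'),\varphi(y)-\varphi(y')]\big)\\
&=\sum_{z,z'}r_\alpha(z)r_\beta(z')\,e_p(\xi[z,z'])\ \le\ p^{3/2}\sqrt{E(\alpha)E(\beta)} .
\end{aligned}
$$
By Lemma A.2, $\rho_m(F_\xi)\le Cp^{3/2}(\log^3p+m/p)$. We conclude by (5.1), (5.2) and the triangle inequality for $\rho_m^{1/4}$. $\square$

## 6. Lower bounds for explicit matrices

Both estimates of Section 5 pass to submatrices, so the final bound does too.

**Theorem 6.1.** *For every odd prime $p$, every $n\times n$ submatrix $M$ of $M_p$ satisfies*
$$\operatorname{rank}_\pm(M)\ge\frac{c\,n}{p^{7/8}\log^{7/4}p}.$$
*In particular, with $N=p^2-1$,*
$$\operatorname{rank}_\pm(M_p)\ge\frac{c\,N^{9/16}}{\log^{7/4}N}.$$

*Proof.* Let $k=n/\operatorname{rank}_\pm(M)$ and $k_0=p^{7/8}\log^{7/4}p$. We must show that $k\le Ck_0$, and we may assume that $k\ge k_0$. By Proposition 5.1, there is an absolute constant $C_1\ge1$ such that
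$$m=\big\lceil C_1p^{9/8}\log^{1/4}p\big\rceil$$
satisfies $m\ge\|M_p\|^2/k_0\ge\|M\|^2/k$. For this value we have $\log^3p\le Cm/p$, so Proposition 5.2 gives
$$\rho_m(M)\le\rho_m(M_p)\le Cm\sqrt p\,\log^4p .$$
By Theorem 4.1,
$$k^5\le Cp\,m^3\log^8p\le Cp^{35/8}\log^{35/4}p=Ck_0^5 . \qquad\square$$

**Corollary 6.1.** *For every $\ell\ge4$ there is a function $f:\{0,1\}^\ell\times\{0,1\}^\ell\to\{-1,1\}$ whose matrix is computable deterministically in time $2^{O(\ell)}$ and whose unbounded-error communication complexity is at least $9\ell/16-O(\log\ell)$.*

*Proof.* By Bertrand's postulate, there is an odd prime $p$ between $2^{\ell/2-1}$ and $2^{\ell/2}$. Exhaustive search finds it, together with a quadratic nonresidue that defines $\mathbb F$. Pad $M_p$ with ones to size $2^\ell\times2^\ell$. This does not decrease the sign-rank. By Paturi and Simon (1986), the unbounded-error communication complexity equals $\log_2\operatorname{rank}_\pm$ up to an additive constant. $\square$

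Given the prime and the nonresidue, $f$ can be evaluated in time polynomial in $\ell$. The bound should be compared with Forster's $\ell/2$ for the inner product function.

Theorem 4.1 has a limit of its own. Every sign matrix satisfies $\|M\|^2\ge n$ and $\rho_m(M)\ge\min(m,n)$, so its inequality holds automatically when $k\le n^{3/8}$. A better choice of matrix could thus raise the exponent to at most $5/8$ by this method.

## Appendix: Technical lemmas

We use the following result as a black box. It is the prime-field case of the incidence bound of Lewko (2026, Theorem 1).

**Theorem A.1** (Lewko). *There is an absolute constant $C_0\ge1$ such that, for every prime $p$, the number of incidences between $a$ points and $b$ lines in $\mathbb F_p^2$ is at most*
$$C_0\big((ab)^{2/3}+a+b+ab/p\big).$$

The next lemma follows from it by known arguments, and we include the proof for completeness. The reduction from energy on the paraboloid to incidences is due to Mockenhaupt and Tao (2004). The count of right angles follows Pach and Sharir (1992).

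**Lemma A.1.** *If $S\subset\mathbb F^*$ has $s$ elements, then $E(\mathbf 1_S)\le C(s^2\log p+s^3/p)$.*

*Proof.* Regard $\mathbb F$ as a plane over $\mathbb F_p$. Call $u$ and $v$ perpendicular if $\operatorname{Tr}(uv^p)=0$. No nonzero vector is perpendicular to itself, because $\operatorname{Tr}(u^{p+1})=2\operatorname{Nm}u\neq0$.

The energy counts the solutions in $S$ of $\varphi(x_1)+\varphi(x_2)=\varphi(x_3)+\varphi(x_4)$. Write $x_3=x$, $x_1=x+u$ and $x_2=x+v$, so that $x_4=x+u+v$. The last coordinate of the equation becomes
$$0=\operatorname{Nm}(x+u+v)+\operatorname{Nm}x-\operatorname{Nm}(x+u)-\operatorname{Nm}(x+v)=\operatorname{Tr}(uv^p).$$
It thus suffices to count the triples $(x,x+u,x+v)\in S^3$ with $u$ perpendicular to $v$. At most $2s^2$ of them have $u=0$ or $v=0$.

Every other triple determines two distinct perpendicular lines through $x$: the line $L$ containing $x+u$ and the line $L'$ containing $x+v$. Let $n_L=|S\cap L|$. At the cost of a factor $2$, assume that $n_L\ge n_{L'}$. A given $L$ then accounts for at most $n_L^3$ triples. It also accounts for at most $sn_L$ triples, because $x$ is the foot of the perpendicular from $x+v$ to $L$. Hence
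$$E(\mathbf 1_S)\le2s^2+2\sum_{L:\,n_L\ge2}\min(n_L^3,\,sn_L).$$

Put $r_0=2C_0(1+s/p)$. Two points determine a line, so $\sum_{n_L\ge2}n_L^2\le2s^2$. The lines with $n_L<r_0$ therefore contribute at most $2r_0s^2\le C(s^2+s^3/p)$ to the sum.

For $r\ge r_0$, let $b$ be the number of lines with $r\le n_L<2r$. Theorem A.1 gives
$$rb\le C_0\big((sb)^{2/3}+s\big)+rb/2,$$
so $b\le C(s^2/r^3+s/r)$. These lines contribute at most $b\min(8r^3,2sr)\le Cs^2$. Since $n_L\le p$, there are at most $C\log p$ dyadic values of $r$ to consider. $\square$

**Lemma A.2.** *Every $\alpha\in\mathcal B(m)$ indexed by $\mathbb F^*$ satisfies $E(\alpha)\le C(\log^3p+m/p)$.*

*Proof.* The quantity $E(\alpha)^{1/4}$ is the normalized $L^4$ norm of the Fourier transform of $\sum_x\alpha_x\delta_{\varphi(x)}$, so it obeys the triangle inequality. Write $\alpha=\int_0^1\mathbf 1_{\{\alpha>t\}}\,dt$, and let $s(t)$ be the size of $\{\alpha>t\}$. Lemma A.1 gives
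$$
E(\alpha)^{1/4}\le C\log^{1/4}p\int_0^1s(t)^{1/2}\,dt+Cp^{-1/4}\int_0^1s(t)^{3/4}\,dt .
$$
We have $s(t)\le p^2$ and $\int_0^12t\,s(t)\,dt=|\alpha|_2^2\le1$. By the Cauchy–Schwarz inequality,
$$
\int_0^1s(t)^{1/2}\,dt\le1+\Big(\int_{1/p}^1t\,s(t)\,dt\Big)^{1/2}\Big(\int_{1/p}^1\frac{dt}t\Big)^{1/2}\le C\sqrt{\log p}.
$$
We also have $s(t)\le\min(\sqrt m/t,\,1/t^2)$. Splitting the integral at $t=m^{-1/2}$ gives $\int_0^1s(t)^{3/4}\,dt\le6m^{1/4}$. The lemma follows. $\square$

The last lemma is a standard application of the work of Deligne and Katz.

**Lemma A.3.** *Let $\psi$ be a nontrivial additive character of $\mathbb F_p$, and let $\chi$ be any character of $\mathbb F^*$. Then*
$$\Big|\sum_{z\in\mathbb F^*}\chi(z)\,\psi(\operatorname{Tr}z+\operatorname{Nm}z)\Big|\le2p .$$

*Proof.* The sum equals $\sum_{t\in\mathbb F_p^*}\psi(t)\operatorname{Kl}(t)$, where
$$\operatorname{Kl}(t)=\sum_{\operatorname{Nm}z=t}\chi(z)\psi(\operatorname{Tr}z).$$
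By Katz (1988, Theorem 4.1.1 and Section 8.8), $-\operatorname{Kl}$ is the trace function of a lisse sheaf $\mathcal K$ on $\mathbb G_m/\mathbb F_p$. This sheaf has rank $2$ and is pure of weight $1$. It is tame at $0$, and both of its breaks at $\infty$ equal $1/2$.

Let $\mathcal F=\mathcal K\otimes\mathcal L_\psi$, where $\mathcal L_\psi$ is the Artin–Schreier sheaf. Then $\mathcal F$ is pure of weight $1$ and tame at $0$, and both of its breaks at $\infty$ equal $1$. We have $H^0_c(\mathcal F)=0$ because $\mathcal F$ is lisse on an affine curve, and $H^2_c(\mathcal F)=0$ because it is totally wild at $\infty$. The Grothendieck–Ogg–Shafarevich formula gives
$$\dim H^1_c(\mathcal F)=\operatorname{Swan}_0(\mathcal F)+\operatorname{Swan}_\infty(\mathcal F)=2 .$$
By Deligne (1980), the Frobenius eigenvalues on $H^1_c(\mathcal F)$ have weight at most $2$, that is, modulus at most $p$. The trace formula completes the proof. $\square$
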